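\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\B}{\mathbb B}
\renewcommand{\P}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\QIE}{\operatorname{QIE}}
\newcommand{\SL}{\operatorname{SL}}
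\newcommand{\brho}{\bar\rho}
\DeclareMathOperator*{\essinf}{ess\,inf}

\begin{document}
\title[Quasi-isometric rigidity in higher rank]{Quasi-isometric rigidity\\ for random subsets in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a product of symmetric spaces of noncompact type, Bruhat--Tits buildings and regular trees, of total rank at least two. We prove that a quasi-isometric embedding into $X$ of an irreducible invariant random subset of $X$ agrees, up to a stationary error, with a product of quasi-isometric embeddings of the factors. For Poisson processes and for Bernoulli subsets of irreducible lattices the error grows logarithmically, and this order is optimal. We also show that almost surely neither of two independent samples embeds quasi-isometrically in the other. This proves a conjecture of Li, Yu and Zheng, who treated products of two trees, and answers Ab\'ert's question for $\SL_3(\Z)$.
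\end{abstract}

\maketitle

\section{Introduction}

\subsection{Quasi-isometries of random sets}
Keep each element of a finitely generated group independently with probability $p\in(0,1)$, and restrict the word metric to the resulting \emph{Bernoulli subset}. Ab\'ert \cite{Abe} asked whether two independent Bernoulli subsets are quasi-isometric, and singled out the groups $\Z$ and $\SL_3(\Z)$. The answer is positive for $\Z$ by Basu and Sly \cite{BS}, and for $\Z^n$ by Basu, Sidoravicius and Sly \cite{BSS}.

Li, Yu and Zheng \cite{LYZ} showed that the answer is negative in a product of two regular trees. Their main theorem approximates any quasi-isometric (QI) embedding of a Bernoulli subset into that product by a product map, with error $M+\epsilon\,d(o,x)$ at $x$. They conjectured that this rigidity extends to higher-rank lattices and to Poisson processes on higher-rank symmetric spaces \cite[\S1.1]{LYZ}. In this article we prove the conjecture, nonuniform lattices included, and determine the order of the error.

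\subsection{Structure of QI embeddings}
We first fix the setting.

\begin{notation}
Let $G=G_1\times\dots\times G_m$ act on the $\ell^2$-product $X=X_1\times\dots\times X_m$, where $m\ge1$ and each pair $(G_j,X_j)$ is one of the following:
\begin{enumerate}[label=\rm(\alph*)]
\item a connected noncompact simple Lie group with finite center, and its symmetric space;
\item the group of rational points of a simply connected, absolutely almost simple, isotropic group over a nonarchimedean local field, and its Bruhat--Tits building;
\item the type-preserving automorphism group of a regular tree of finite degree at least $3$, and that tree.
\end{enumerate}
We always assume that $X$ has rank $r\ge2$, and we fix $o\in X$. The target $Y$ is a space of the same kind, with the same rank and with a Weyl group of the same order. The main case is $Y=X$.
\end{notation}

Subsets carry the induced metric. We write $\QIE_{\kappa,C}(Z,Y)$ for the set of maps $\phi\colon Z\to Y$ with
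\[
\kappa^{-1}d(x,y)-C\le d(\phi(x),\phi(y))\le\kappa d(x,y)+C\qquad(x,y\in Z),
\]
and $\QIE(Z,Y)$ for the union of these sets over $\kappa\ge1$, $C\ge0$. A \emph{product embedding} $X\to Y$ is a map which, after reordering the factors of $Y$, equals $\Phi_1\times\dots\times\Phi_m$ with $\Phi_j\in\QIE(X_j,Y_j)$.

A lattice $\Gamma<G$ is \emph{irreducible} if $\Gamma G_j$ is dense in $G$ for each $j$. Let $L$ be either $G$ or an irreducible lattice. Let $\mu\neq0$ be a locally finite $L$-invariant measure on $X$ whose support $X_\mu$ is $L$-cocompact. A \emph{sample} is the support $D$ of a Poisson process of intensity $\mu$. Examples are Poisson processes on symmetric spaces, Bernoulli subsets of the vertices of a product of trees or buildings, and the orbit images of Bernoulli subsets of $\Gamma$. For the last one, take $\mu=-\log(1-p)\sum_{\gamma\in\Gamma}\delta_{\gamma o}$.

\begin{thmx}\label{tA}
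Let $D$ be a sample in $X$, and let $\kappa\ge1$, $C\ge0$. There are a constant $A$ and a finite random variable $M$ such that, almost surely, every $\phi\in\QIE_{\kappa,C}(D,Y)$ admits a product embedding $\Phi\colon X\to Y$ with
\[
d(\phi(x),\Phi(x))\le M+A\log(1+d(o,x))\qquad\text{for all }x\in D.
\]
This order is optimal: almost surely there is a $2$-bi-Lipschitz bijection $\phi\colon D\to D$ such that
\[
\limsup_{x\in D,\ d(o,x)\to\infty}\frac{d(\phi(x),\Phi(x))}{\log d(o,x)}>0\qquad\text{for every }\Phi\in\QIE(X,X).
\]
\end{thmx}

If $X=Y$ is an irreducible symmetric space, each element of $\QIE(X,X)$ is at bounded distance from an isometry \cite{KL,FW}. In that case $\phi$ is logarithmically close to an isometry.

The existence of $\Phi$ does not depend on spatial independence. An \emph{invariant random set} is a random nonempty closed subset of $X$ with $G$-invariant law. We call it \emph{irreducible} if this law is ergodic under each $G_j$. For $m=1$ this just means ergodic.

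\begin{thmx}\label{tB}
Let $\Pi$ be an irreducible invariant random set in $X$, or a sample. Given $\kappa$ and $C$, there are constants $\kappa',C'$ and a measurable function $\cR(Z,x)\in[0,\infty]$ of a closed set $Z\subseteq X$ and a point $x\in X$ such that:
\begin{enumerate}[label=\rm(\roman*)]
\item $\cR(gZ,gx)=\cR(Z,x)$ for $g\in G$, and $\cR$ is nonincreasing in $Z$.
\item Almost surely $\cR(\Pi,x)<\infty$ for all $x$.
\item Almost surely, every $\phi\in\QIE_{\kappa,C}(\Pi,Y)$ admits a product embedding $\Phi\in\QIE_{\kappa',C'}(X,Y)$ with $d(\phi(x),\Phi(x))\le\cR(\Pi,x)$ for all $x\in\Pi$.
\item If $\Pi$ is a sample, there is $c>0$ with $\P(\cR(\Pi,x)>t)\le\exp(-e^{ct})$ for all $x\in X_\mu$ and $t\ge1/c$.
\end{enumerate}
\end{thmx}

For Bernoulli subsets of a product of two trees, parts (i)--(iii) correspond to the second theorem of \cite{LYZ}. A remark there anticipates a tail of order $e^{-ct^2}$. Part (iv) and Theorem~\ref{tA} are new in that case too.

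\subsection{Rigidity properties}
The next statement needs no ergodicity.

\begin{thmx}\label{tC}
Let $\Pi$ be any invariant random set in $X$, or a sample in $X$. Let $D$ be an independent sample in $Y$. Then almost surely $\QIE(\Pi,D)=\emptyset$.
\end{thmx}

\begin{thmx}\label{tD}
Let $D$ be a sample in $X$. Given $\kappa$ and $C$, there is a constant $\lambda$ such that almost surely
\[
d(\phi(x),x)\le\lambda+\cR(D,x)\qquad\text{for all }\phi\in\QIE_{\kappa,C}(D,D)\text{ and }x\in D.
\]
\end{thmx}

In terms of Cayley graphs we obtain the following. All three parts apply to $\SL_3(\Z)$.

\begin{corx}\label{cE}
Let $\Gamma<G$ be a cocompact lattice, or a finitely generated irreducible lattice when $G$ has no factor of type \textup{(c)}. Give $\Gamma$ a word metric, and let $D_1,D_2$ be independent Bernoulli subsets of $\Gamma$ with parameters in $(0,1)$. Almost surely:
\begin{enumerate}[label=\rm(\roman*)]
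\item There is no QI embedding $D_1\to D_2$.
\item Every QI embedding $D_1\to D_1$ moves each $\gamma\in D_1$ by $O(\log(2+|\gamma|))$.
\item If $G$ is a simple Lie group with trivial center and $\Gamma$ is nonuniform, then every QI embedding $\phi\colon D_1\to\Gamma$ satisfies $d(\phi(\gamma)o,\Phi(\gamma o))=O(\log(2+|\gamma|))$ for some isometry $\Phi$ of $X$ that commensurates $\Gamma$.
\end{enumerate}
\end{corx}

We make no claim for targets with a larger Weyl group, where a flat need not be mapped near a flat \cite{FW}, or for buildings outside the list above.

\subsection{Background and related work}
Theorem~\ref{tB} has two known special cases. The case $\Pi=X$ belongs to the rigidity theory of Kleiner--Leeb \cite{KL} and Eskin--Farb \cite{EF}, which was extended to embeddings by Fisher--Whyte \cite{FW} and Nguyen \cite{Ngu}. The case where $\Pi$ is a random translate of a lattice orbit was studied by Eskin \cite{Esk}, Dru\c tu \cite{Dru}, Wortman \cite{Wor}, Fisher--Nguyen \cite{FN} and Nguyen \cite{Ngu}.

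We use several ideas from these works. Following Eskin, we first control the images of typical flats, and we detect hyperplanes by means of other flats. We do so in asymptotic cones, as in \cite{Dru}, and we select the flats by the ergodic theorem, as in \cite{FN}. Proposition~\ref{p:cone} builds on the observation of \cite{FW} that a bi-Lipschitz flat is flat outside codimension two. Chains of half-flats are used in \cite{Ngu} to split embeddings of the whole space. From \cite{LYZ} we take the comparison of two fibers at a common good point, the exchange of isolated pairs of points, and the plan of comparing the number of product maps with the probability of avoiding holes.

The arguments of \cite{Esk,Dru,FN,LYZ} go on to construct a boundary map and prove its continuity. We use no boundary map. We attach a point $\Psi(g)\in Y$ to almost every $g\in G$, and show directly that $\Psi$ is coarsely Lipschitz for a suitable generating set of $G$. This is what allows arbitrary irreducible invariant sets. Our counting takes place inside a single flat, so it does not need $X$ to be a product.

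\subsection{Organization of the article}
Section~\ref{s2} lists the results we quote. Sections~\ref{s3} and~\ref{s4} show that on a typical flat, $\phi$ is close to a map given by $r$ functions of one variable. In Section~\ref{s5} we glue these maps and prove Theorem~\ref{tB} for invariant sets. Section~\ref{s6} treats samples and proves Theorem~\ref{tA}. The remaining statements are proved in Section~\ref{s7}. Two elementary geometric lemmas are proved in the appendix.

\section{Preliminaries}\label{s2}

Balls are closed. The letters $A$ and $c$ denote large and small positive constants which may change from line to line. The spaces $X$ and $Y$ are proper and CAT(0), and a ball of radius $n\ge1$ in either is covered by $e^{An}$ unit balls. We refer to \cite{BH} for convexity in CAT(0) spaces.

\subsection{Flats and hyperplanes}
A \emph{flat} is an isometric copy of $\R^r$. A \emph{hyperplane} of a flat is any affine hyperplane parallel to a reflection hyperplane of the finite Weyl group $W$. The hyperplanes through a point cut the flat into $|W|$ \emph{chambers}.

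The choice of $o$ does not affect our results, so we take it to be the origin of a standard flat $F\subseteq X$, which we regard as a vector space. We use three standard facts.

\begin{enumerate}[label=\rm(G\arabic*)]
\item There is a subgroup $\Lambda\cong\Z^r$ of $G$ with a basis $a_1,\dots,a_r$, each lying in one factor of $G$, such that $a_i$ translates $F$ by a vector $e_i$ and the $e_i$ span the edges of a chamber. We write $v=\sum v_ie_i$ and $P_i=\{v_i=0\}$, and give $\Lambda$ the metric of $\Lambda o$.
\item For each hyperplane $P\subseteq F$ through $o$ there is $u_P\in G$ with $F\cup u_PF=P\times(\ell\cup\ell')$. Here $\ell,\ell'$ are geodesics in a tree or rank-one symmetric space, with exactly one common end. The element $u_i=u_{P_i}$ commutes with $a_j$ for $j\ne i$. We let $U$ be the finite set consisting of $1$ and the $u_P$.
\item For a large constant $c_0$, the group $G$ is generated by the compact symmetric set
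\[
S=\bigl\{s\in G:\ d(sv,v)\le c_0\text{ throughout one of the }2r\text{ half-spaces }\{\pm v_i\ge0\}\bigr\}.
\]
Moreover, for $x,y\in X$ there are $g\in G$ and $a\in\Lambda$ with $d(x,go)<c_0$ and $d(y,gao)<c_0$.
\end{enumerate}

In cases (a) and (b), take $a_i$ in a maximal split torus along the $i$th fundamental coweight, and take $u_P\ne1$ in a root group belonging to $P$. Every element of the root group of a simple root, or of its negative, has a $\Lambda$-conjugate in $S$. These root groups generate $G_j$; see \cite[Chapter~I, \S\S1.5 and 2.3]{Mar}. In case (c), take $a_i$ of translation length $2$ and $u_i$ fixing exactly one end of its axis. Then $\langle S\rangle$ contains the stabilizers of both ends. These generate $G_j$, because $G_j$ is doubly transitive on ends. The last assertion of (G3) holds because any two points lie in a translate of $F$.

By the \v Svarc--Milnor lemma, word length with respect to $S$ satisfies
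\begin{equation}\label{e:word}
|g|_S\le A(1+d(o,go))\qquad(g\in G).
\end{equation}

\subsection{Asymptotic cones}
Fix a nonprincipal ultrafilter $\omega$ on $\N$. Let $\B=\lim_\omega(Y,d/R_n,y_n)$, where $R_n\to\infty$. We quote the following from Kleiner and Leeb \cite{KL}. See \S\S4.2--4.6 and \S5 there for (B1) and (B2), Corollary~7.2.4 for (B3), and \S3.6 for (B4).

\begin{enumerate}[label=\rm(B\arabic*)]
\item $\B$ is a complete CAT(0) Euclidean building of rank $r$. Its apartments are its flats, and they are the ultralimits of flats of $Y$. The space of directions $\Sigma_p\B$ is a spherical building. Its apartments have $|W|$ chambers and are the sets $\Sigma_p\cA$, for apartments $\cA\ni p$.
\item A finite union of apartments $\cA_k\ni p$ is, near $p$, the geodesic cone over the finite complex $\bigcup_k\Sigma_p\cA_k$.
\item The image of a bi-Lipschitz embedding $\R^r\to\B$ lies in finitely many apartments.
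\item Every point of a spherical building has an antipode in every apartment.
\end{enumerate}

\begin{lemma}\label{l:max}
Let $\cA,\cA'$ be apartments of $\B$ and $z\in\cA\setminus\cA'$. Then some unit speed ray $\gamma\subseteq\cA$ from $z$ satisfies $d(\gamma(t),\cA')=d(z,\cA')+t$ for all $t\ge0$.
\end{lemma}

\begin{proof}
Let $p$ be the projection of $z$ to $\cA'$. By (B4), the segment $[p,z]$ extends geodesically by a ray in $\cA$. Along the extended geodesic, $d(\cdot,\cA')$ is convex and $1$-Lipschitz, and its initial slope is $1$.
\end{proof}

\subsection{Ergodic theory}
We use the Howe--Moore theorem: in a unitary representation of $G_j$ without nonzero invariant vectors, matrix coefficients vanish at infinity (\cite{HM}; see \cite{LM} for trees). So if every $G_j$ is ergodic on a probability space, then every $a_i$ is mixing on it.

\begin{fact}\label{f:erg}
Let $E\subseteq\Z^r$ be a stationary random set. Almost surely on $\{E\ne\emptyset\}$, the set $E$ has positive density and $d(v,E)=o(|v|)$ as $v\to\infty$.
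\end{fact}

Indeed, by the pointwise ergodic theorem and inclusion--exclusion, the density of $E$ in $nQ$ converges for every box $Q$ with rational vertices. The limit is the conditional probability of $\{0\in E\}$ given the invariant $\sigma$-algebra, which is almost surely positive on $\{E\neq\emptyset\}$.

\section{Flats to flats}\label{s3}

In this section and the next, $\kappa$ and $C$ are fixed, $\Pi\subseteq X$ is a nonempty closed set, and $\phi\in\QIE_{\kappa,C}(\Pi,Y)$. Throughout the article we extend $\phi$ to $X$ by precomposing with a nearest-point map. The extension satisfies the QI inequalities for $x,y\in X$ with additive constant
\begin{equation}\label{e:add}
C+\kappa\,d(x,\Pi)+\kappa\,d(y,\Pi).
\end{equation}

\subsection{The irregularity radius}
We measure the scale beyond which $\Pi$ is nearly dense in the flat $gF$ and in many flats branching from it.

\begin{definition}\label{d:rho}
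Let $0<\epsilon\le1/2$ and $g\in G$. Define $\rho_\epsilon(\Pi,g)$ as the least integer $R_0\ge1/\epsilon$, or $\infty$ if there is none, such that the following holds for all integers $R\ge R_0$. For every $v\in F$ with $|v|\le R/\epsilon$ there is $a\in\Lambda$ with $d(ao,v)\le\epsilon R$ and
\[
d(gauw,\Pi)\le\epsilon R\qquad\text{for all }u\in U\text{ and all }w\in F\text{ with }|w|\le R/\epsilon.
\]
Put $\brho_\epsilon(\Pi,g)=\max_{u\in U}\rho_\epsilon(\Pi,gu)$. We call $g$ \emph{regular} if $\rho_\epsilon(\Pi,g)<\infty$ for all $\epsilon$. We call $g$ \emph{admissible} if $gau$ is regular for all $a\in\Lambda$ and $u\in U$.
\end{definition}

We often omit $\Pi$ from the notation. The function $\rho_\epsilon$ is measurable, invariant under simultaneous translation of $\Pi$ and $g$, and nonincreasing in $\Pi$ and in $\epsilon$. Taking $v=w=o$ and $u=1$ gives $d(go,\Pi)\le\rho_\epsilon(g)$. For $\Pi=X$, every $g$ is admissible and $\brho_\epsilon$ is constant.

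\begin{lemma}\label{l:reg}
If $\Pi$ is an invariant random set, then each fixed $g\in G$ is almost surely admissible.
\end{lemma}

\begin{proof}
It suffices to show that each $g$ is almost surely regular. Apply Fact~\ref{f:erg} to the sets $\{a\in\Lambda:d(gao,\Pi)\le t\}$, $t\in\N$. This shows that for each $g$, almost surely $d(gv,\Pi)=o(|v|)$ on $F$. Hence, for fixed $\epsilon$, the quantity
\[
N(g)=\max_{u\in U}\,\sup_{w\in F}\bigl(d(guw,\Pi)-\epsilon^2|w|/2\bigr)
\]
is almost surely finite. Now apply Fact~\ref{f:erg} to $E=\{a:N(ga)\le t\}$, with an integer $t\ge N(g)$. For large $R$, every $v$ with $|v|\le R/\epsilon$ is within $\epsilon R$ of $ao$ for some $a\in E$. For this $a$ and $|w|\le R/\epsilon$ we have $d(gauw,\Pi)\le t+\epsilon R/2\le\epsilon R$.
\end{proof}

\subsection{Flats in the asymptotic cone}
For a hyperplane $P\subseteq F$, let $T_P$ be the space obtained by attaching a third half-space to $F$ along $P$. It is the product of $P$ with an infinite tripod.

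\begin{prop}\label{p:cone}
Let $f\colon F\to\B$ be a map which, for every hyperplane $P\subseteq F$, extends to a bi-Lipschitz embedding of $T_P$. Then $f(F)$ is an apartment. For each $x\in F$, the map $f$ sends the hyperplanes through $x$ bijectively to the hyperplanes of this apartment through $f(x)$.
\end{prop}

\begin{proof}
\textbf{Step 1.} We describe $f$ near a point $x$. Put $p=f(x)$. For each hyperplane $P\ni x$, the space $T_P$ is a union of three copies of $\R^r$. By (B3) and (B2), near $p$ the images of all these copies lie in the cone over one finite subcomplex of $\Sigma_p\B$. Each image is closed. By invariance of domain, it contains the (truncated) cone over every open chamber whose cone it meets. For dimension reasons these open cones are dense in it. So each image is, near $p$, the cone over a union of chambers; compare \cite[Corollary~6.2.3]{KL}.

Let $\cK_x$ be this union of chambers for $f(F)$. Since $f(F)$ is a manifold, each panel (codimension-one face) of $\cK_x$ lies in exactly two of its chambers.

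Each closed side of $P$ in $F$ is the intersection of two of the three copies of $\R^r$. Each face $\sigma$ of a chamber of $F$ with tip $x$ is an intersection of such sides. By injectivity, $f(\sigma)$ is near $p$ the cone over a subcomplex $\cK_\sigma\subseteq\cK_x$. A chamber $\sigma$ is the closure of its interior, so in that case $\cK_\sigma$ is a nonempty union of chambers. These $|W|$ unions partition the set of chambers of $\cK_x$.

\textbf{Step 2.} Call $x$ \emph{flat} if $\cK_x$ is an apartment of $\Sigma_p\B$. By (B1) and (B2), this means that $f(F)$ agrees near $p$ with an apartment $\cA$. Suppose $x$ is flat. Then $\cK_x$ has $|W|$ chambers, so $\cK_\sigma$ is a single chamber for each chamber $\sigma$. Faces are intersections of chambers, so $\sigma\mapsto\cK_\sigma$ is an isomorphism of Coxeter complexes. Such an isomorphism preserves walls, since walls are the fixed sets of the nontrivial automorphisms fixing a panel pointwise. Thus $f$ matches the germs at $x$ of hyperplanes of $F$ with the germs at $p$ of hyperplanes of $\cA$.

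\textbf{Step 3.} We show that every $x$ is flat. Let $\tau$ be a panel of $\cK_x$, and let $C_\tau$ be a short open cone over its interior, with $p$ removed. The two chambers of $\cK_x$ containing $\tau$ lie in a common apartment $\Sigma_p\cA$. So near each point of $C_\tau$, the set $f(F)$ agrees with $\cA$, and $C_\tau$ agrees with a hyperplane of $\cA$. By Step~2, the connected set $f^{-1}(C_\tau)$ agrees locally with hyperplanes of $F$. It therefore lies in a single hyperplane. This hyperplane contains $x$, because $p$ is in the closure of $C_\tau$.

Consequently, near $x$, the interior of a chamber $\sigma$ is mapped into the complement of the closures of the cones $C_\tau$. By connectedness, $\cK_\sigma$ is a single chamber. Hence $\cK_x$ has exactly $|W|$ chambers.

Fix a chamber $\mathfrak c$ of $\cK_x$. Since each panel lies in two chambers, $\cK_x$ contains a gallery from $\mathfrak c$ of every type. Galleries of reduced type are minimal, so $\cK_x$ contains a chamber at each Weyl distance from $\mathfrak c$. By counting, it contains exactly one. Every reduced word extends to a reduced word for the longest element. So every chamber of $\cK_x$ lies on a minimal gallery from $\mathfrak c$ to the unique chamber of $\cK_x$ opposite to $\mathfrak c$. Thus $\cK_x$ is the apartment spanned by these two chambers.

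\textbf{Step 4.} The set $f(F)$ is now closed, connected, and locally an apartment. By \cite[Proposition~II.4.14]{BH} it is convex. It is a complete simply connected flat manifold, hence an apartment. By Step~2, the image of a hyperplane is closed, connected and locally a hyperplane, so it is a hyperplane. The bijectivity also follows from Step~2.
\end{proof}

A \emph{test sequence} is a sequence $(\Pi_n,\phi_n,g_n,R_n)$ with $\phi_n\in\QIE_{\kappa,C}(\Pi_n,Y)$, $g_n\in G$ and $R_n\in\N$, such that for each $\epsilon$ we have $R_n\ge\rho_\epsilon(\Pi_n,g_n)$ for all large $n$. In particular $R_n\to\infty$. Its \emph{blow-down} is
\[
f\colon F\to\B=\lim\nolimits_\omega\bigl(Y,d/R_n,\phi_n(g_no)\bigr),\qquad f(v)=\bigl[\phi_n(g_n(R_nv))\bigr].
\]

\begin{lemma}\label{l:blow}
The blow-down of a test sequence is $\kappa$-bi-Lipschitz and satisfies the hypothesis of Proposition~\ref{p:cone}.
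\end{lemma}

\begin{proof}
Consider a hyperplane $v+P$, where $o\in P$. Definition~\ref{d:rho} gives $b_n\in\Lambda$ with $d(b_no,R_nv)=o(R_n)$ and the following property: the points of $g_nb_n(F\cup u_PF)$ at distance $O(R_n)$ from $g_no$ are at distance $o(R_n)$ from $\Pi_n$. By (G2), the rescaled ultralimit of these sets is $T_{v+P}$. By \eqref{e:add}, the maps $\phi_n$ induce a $\kappa$-bi-Lipschitz embedding of it, which extends $f$.
\end{proof}

If $g$ is regular, then $(\Pi,\phi,g,n)$ is a test sequence. We denote its blow-down by $f_g$. It takes values in the cone $Y_\omega=\lim_\omega(Y,d/n)$ with a fixed base point, which does not depend on $g$. If $g$ and $ga$ are regular and $a\in\Lambda$, then $f_{ga}=f_g$.

\subsection{Flats in the target}

\begin{prop}[Flats to flats]\label{p:flat}
If $g$ is regular, there is a unique flat $F_g\subseteq Y$ whose ultralimit in $Y_\omega$ is $f_g(F)$. For any test sequence in which every $g_n$ is regular, the image of the blow-down is the ultralimit of the flats $F_{g_n}$.
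\end{prop}

\begin{proof}
Suppose two flats have the same ultralimit in $Y_\omega$. On each, the distance to the other is convex and sublinear, hence constant. So they are parallel, and they coincide because $Y$ has rank $r$. This proves uniqueness.

Fix $0<\delta\le1/(16\kappa)$. There is $\epsilon$, depending only on $\delta,\kappa,C$, with two properties.
\begin{enumerate}[label=\rm(\alph*)]
\item For each integer $R\ge\rho_\epsilon(g)$ there are a flat $Q_R\subseteq Y$ and a $\kappa$-bi-Lipschitz bijection $h_R\colon F\to Q_R$ with $d(\phi(gv),h_R(v))\le\delta R$ for $|v|\le R$.
\item Let $R\ge1/\epsilon$, let $Q,Q'\subseteq Y$ be flats, and let $z\in Q$. If $Q\cap B(z,R/\kappa)$ lies within $R/(2\kappa)$ of $Q'$, then $d(z,Q')\le\delta R$.
\end{enumerate}
Indeed, counterexamples to (a) with $\epsilon\to0$ would form a test sequence. By Lemma~\ref{l:blow} and (B1), its blow-down is a $\kappa$-bi-Lipschitz bijection $h\colon F\to\R^r$ followed by the rescaled ultralimit of isometric embeddings $\iota_n\colon\R^r\to Y$. The maps $v\mapsto\iota_n(R_nh(v/R_n))$ then satisfy (a) for $\omega$-almost all $n$, a contradiction. Counterexamples to (b) with $R\to\infty$ would contradict Lemma~\ref{l:max} in the ultralimit.

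\emph{Claim.} For integers $\rho_\epsilon(g)\le R\le T$ and $|v|\le R$, we have $d(\phi(gv),Q_T)\le3\delta R$.

We use downward induction on $R$. If $R\ge T/2$, the claim follows from (a). Otherwise, the claim for $2R$ and (a) show that $h_{2R}(\{|w|\le2R\})$ lies within $8\delta R\le R/(2\kappa)$ of $Q_T$. For $|v|\le R$, this set contains $Q_{2R}\cap B(h_{2R}(v),R/\kappa)$. So (b) gives $d(h_{2R}(v),Q_T)\le\delta R$, and (a) gives the claim.

The flats $Q_T$ all meet a fixed ball. A subsequence therefore converges to a flat $Q$ with
\begin{equation}\label{e:near}
d(\phi(gv),Q)\le3\delta R\qquad\text{for all integers }R\ge\rho_\epsilon(g)\text{ and all }|v|\le R.
\end{equation}
Let $Q_\omega\subseteq Y_\omega$ be its ultralimit. Then $d(f_g(v),Q_\omega)\le3\delta\kappa\,d(f_g(v),f_g(o))$. Since $3\delta\kappa<1$, Lemma~\ref{l:max} forces $f_g(F)=Q_\omega$. Thus $F_g=Q$ exists, and by uniqueness it does not depend on $\delta$.

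Finally, consider a test sequence with all $g_n$ regular. For every $\delta$, \eqref{e:near} shows that its blow-down $f(v)$ lies within $3\delta\max\{1,|v|\}$ of the ultralimit of the $F_{g_n}$. So the apartment $f(F)$ is contained in that apartment, and the two are equal.
\end{proof}

\section{Hyperplanes to hyperplanes}\label{s4}

The aim of this section is to describe $\phi$ on one flat by maps of the following form.

\begin{definition}\label{d:split}
A map $\theta\colon\Lambda\to Y$ is \emph{split} if it takes values in one flat and has the form
\[
\theta\bigl(a_1^{k_1}\cdots a_r^{k_r}\bigr)=\theta(1)+\sum_{i=1}^r\psi_i(k_i)\,e_i'.
\]
Here $e_1',\dots,e_r'$ are the unit edge vectors of a chamber of that flat, and $\psi_i\colon\Z\to\R$ are arbitrary functions with $\psi_i(0)=0$.
\end{definition}

We identify the ultralimit of $F_g$ in $Y_\omega$ with the space of translations of $F_g$.

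\begin{prop}\label{p:split}
There are $\epsilon$ and $A$, depending only on $\kappa$, $C$ and the spaces, with the following property. Given $\Pi$ and $\phi$, one can assign a point $\Psi(g)\in F_g$ to each admissible $g$ so that:
\begin{enumerate}[label=\rm(\roman*)]
\item $d(\phi(go),\Psi(g))\le A\brho_\epsilon(g)$.
\item The map $a\mapsto\Psi(ga)$ is split, and $e_i'$ is the direction of the ray $f_g(\R_+e_i)$.
\item $\Psi(g)$ depends only on the blow-downs $f_{gu}$, $u\in U$.
\end{enumerate}
\end{prop}

We first look at two branching flats in the cone.

\begin{lemma}\label{l:branch}
Let $(\Pi_n,\phi_n,g_n,R_n)$ and $(\Pi_n,\phi_n,g_nu_i,R_n)$ be test sequences with all $g_n$ and $g_nu_i$ regular. Let $f$ be the blow-down of the first, and let $\cA,\cA'$ be the ultralimits of $F_{g_n},F_{g_nu_i}$. Then
\[
d(y,\cA')=\max\{0,-\beta(y)\}\qquad(y\in\cA),
\]
where $\beta$ is an affine function on $\cA$ with unit gradient and zero set $f(P_i)$.
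\end{lemma}

\begin{proof}
The two sequences define the same cone. The maps $\phi_n$ induce an embedding of the ultralimit $T_{P_i}$ of $g_n(F\cup u_iF)$. By Proposition~\ref{p:flat}, it sends the two limit flats onto $\cA$ and $\cA'$. So $\cA\cap\cA'$ is the image of one side of $P_i$. By Proposition~\ref{p:cone}, this is a half-space $\{\beta\ge0\}$ bounded by $f(P_i)$. The convex function $d(\cdot,\cA')$ on $\cA$ vanishes exactly on this half-space, so it depends only on $\beta$. By Lemma~\ref{l:max} its slope has absolute value $1$ wherever it is positive.
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{p:split}]
\textbf{Step 1.} We define hyperplanes $P_i'(g)\subseteq F_g$. Apply Lemma~\ref{l:branch} with constant data and $R_n=n$. It shows that the convex function $d(\cdot,F_{gu_i})$ on $F_g$ has asymptotic slope $\max\{0,-\beta(v)\}$ in each direction $v$. Here $\beta$ is a unit linear form with kernel $f_g(P_i)$. We view $\beta$ as an affine function on $F_g$, defined up to a constant.

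A convex function is nonincreasing in every direction of zero asymptotic slope. Hence
\[
d(y,F_{gu_i})=\vartheta(\beta(y))\qquad(y\in F_g),
\]
where $\vartheta$ is convex and nonincreasing, with asymptotic slopes $-1$ at $-\infty$ and $0$ at $+\infty$. Let $t_0$ be the least minimizer of $\vartheta(t)+t/2$, and put $P_i'(g)=\{\beta=t_0\}$. This hyperplane is parallel to $f_g(P_i)$ and depends only on the pair $(F_g,F_{gu_i})$.

\textbf{Step 2.} We show that for some $\epsilon=\epsilon(\kappa,C)$,
\begin{equation}\label{e:hyp}
d(\phi(go),P_i'(g))\le\brho_\epsilon(g)\qquad\text{for all admissible }g\text{ and all }i.
\end{equation}
Otherwise, for some $i$, there are counterexamples $(\Pi_n,\phi_n,g_n)$ with $\epsilon_n\to0$. Put $R_n=\brho_{\epsilon_n}(\Pi_n,g_n)$, so that Lemma~\ref{l:branch} applies. The projection $y_n$ of $\phi_n(g_no)$ to $F_{g_n}$ represents the base point $f(o)$ of the cone. Normalize the functions $\beta_n,\vartheta_n$ of Step~1 by $\beta_n(y_n)=0$.

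Since $f(o)\in f(P_i)$, Lemma~\ref{l:branch} shows that the nonincreasing functions $\vartheta_n(R_nt)/R_n$ have ultralimit $\max\{0,-t\}$. So for $\omega$-almost all $n$, the convex function $\vartheta_n(t)+t/2$ is larger at $\pm R_n/2$ than at $0$. Its minimizers then lie between these two points, and $d(y_n,P_i'(g_n))\le R_n/2$. Since $\lim_\omega d(y_n,\phi_n(g_no))/R_n=0$, this contradicts the choice of the counterexamples.

\textbf{Step 3.} By Proposition~\ref{p:cone}, the rays $f_g(\R_+e_i)$ are the edges of a chamber. If $e_i'$ are their unit vectors, then $f_g(P_i)$ is spanned by the $e_j'$ with $j\ne i$. So the hyperplanes $P_1'(g),\dots,P_r'(g)$ meet in a single point, which we call $\Psi(g)$. Part (iii) is then clear. The angles between these hyperplanes are determined by the Weyl group, so \eqref{e:hyp} gives (i).

Let $a=a_1^{k_1}\cdots a_r^{k_r}$. We have $f_{ga}=f_g$, so $F_{ga}=F_g$ and $P_i'(ga)$ is parallel to $P_i'(g)$. By (G2), $au_i\in a_i^{k_i}u_i\Lambda$. Hence $F_{gau_i}$, and with it $P_i'(ga)$, depends only on $k_i$. This is (ii).
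\end{proof}

\section{The factor maps}\label{s5}

In this section we prove Theorem~\ref{tB} for an irreducible invariant random set $\Pi$. Take $\epsilon$ from Proposition~\ref{p:split}, and write $\brho=\brho_\epsilon$. Define
\begin{equation}\label{e:R}
\cR_\epsilon(Z,x)=\essinf_{g\in G}\bigl(\brho_\epsilon(Z,g)+d(go,x)\bigr),
\end{equation}
with respect to Haar measure. The field $\cR$ will be a constant multiple of $\cR_\epsilon$. The function $\cR_\epsilon$ is measurable, satisfies (i), and is $1$-Lipschitz in $x$. It satisfies (ii), for any invariant random set, by Lemma~\ref{l:reg} and Fubini's theorem. It remains to prove (iii).

\subsection{Choice of a countable family of flats}
Choose $\rho_*$ with $\P(\brho(\Pi,1)\le\rho_*)\ge2/3$. Call $g$ \emph{good} if $\brho(g)\le\rho_*$. Call $g$ \emph{typical} if it is admissible and, for each $b\in\{a_1^{\pm1},\dots,a_r^{\pm1}\}$, the set $\{n\in\N:gb^n\text{ is good}\}$ has density at least $2/3$.

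Each $a_i$ is ergodic by the Howe--Moore theorem. So, by Lemma~\ref{l:reg} and the theorems of Birkhoff and Fubini, almost surely almost every $g$ is typical. Fix such a $\Pi$. The rest of the proof is deterministic.

Choose a countable dense subgroup $G_0\supseteq\Lambda$ of $G$ in which every element has a shortest $S$-word with all letters in $G_0$. To get one, start from any countable dense subgroup containing $\Lambda$, adjoin the letters of one shortest word for each element, and repeat countably many times.

For almost every $g_0$, all elements of $\cG=g_0G_0$ are typical. Since $G_0$ acts ergodically on $G$, for almost every $g_0$ the coset $\cG$ also meets every set of positive measure in a given countable family. Apply this to the sets $\{g:\brho(g)+d(go,x)<t\}$, with $t$ rational and $x$ in a countable dense set. We obtain a dense coset $\cG$ of typical elements such that
\begin{equation}\label{e:inf}
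\inf_{g\in\cG}\bigl(\brho(g)+d(go,x)\bigr)\le\cR_\epsilon(\Pi,x)\qquad\text{for all }x\in X.
\end{equation}
Two sets of density at least $2/3$ have infinite intersection. Therefore:
\begin{equation}\label{e:both}
\text{for $g,g'\in\cG$ and $b=a_i^{\pm1}$, both $gb^n$ and $g'b^n$ are good for infinitely many $n\in\N$.}
\end{equation}

\subsection{Gluing the split maps}

\begin{proof}[\bf Proof of Theorem~\ref{tB}(iii) for invariant sets]
Let $\phi\in\QIE_{\kappa,C}(\Pi,Y)$, and let $\Psi$ be given by Proposition~\ref{p:split}. All implied constants below depend only on $\kappa$, $C$, $\rho_*$ and the spaces. If $g,g'\in\cG$ are good, then \eqref{e:add} and Proposition~\ref{p:split}(i) give
\begin{equation}\label{e:good}
\kappa^{-1}d(go,g'o)-O(1)\le d(\Psi(g),\Psi(g'))\le\kappa\,d(go,g'o)+O(1).
\end{equation}

\textbf{Step 1.} \emph{For $g\in\cG$, the split map $\theta_g(a)=\Psi(ga)$ is a QI embedding with uniform constants.}

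Fix $i$ and $k,l\in\Z$. Since $r\ge2$, we can choose $j\ne i$. By \eqref{e:both} there is $n$ for which $ga_i^ka_j^n$ and $ga_i^la_j^n$ are both good. Their images under $\Psi$ are at distance $|\psi_i(k)-\psi_i(l)|$, and their orbit points are at distance $|k-l|\,|e_i|$. So \eqref{e:good} shows that each $\psi_i$ is a QI embedding with uniform constants. The same follows for $\theta_g$.

\textbf{Step 2.} \emph{For $g\in\cG$ and $s\in S\cap G_0$, we have $d(\Psi(g),\Psi(gs))=O(1)$.}

Suppose $s$ moves the points of $\{\sigma v_i\ge0\}$ by at most $c_0$, where $\sigma=\pm1$. Choose $j\neq i$, and let $b\in\{a_j,a_j^{-1},a_i^\sigma\}$. The points $b^no$, $n\in\N$, lie in this half-space, so $d(gb^no,gsb^no)\le c_0$. By \eqref{e:both} and \eqref{e:good},
\[
\liminf_{n\to\infty}d\bigl(\theta_g(b^n),\theta_{gs}(b^n)\bigr)=O(1).
\]
Step~1 and Lemma~\ref{l:three} now give $d(\theta_g(1),\theta_{gs}(1))=O(1)$.

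\textbf{Step 3.} \emph{Construction of $\Phi$.}

By Step~2, the choice of $G_0$ and \eqref{e:word},
\begin{equation}\label{e:lip}
d(\Psi(g),\Psi(g'))=O\bigl(1+d(go,g'o)\bigr)\qquad(g,g'\in\cG).
\end{equation}
For $x\in X$, choose $g_x\in\cG$ with $d(g_xo,x)<c_0$, and put $\Phi(x)=\Psi(g_x)$. Given $x,y\in X$, use (G3) and the density of $\cG$ to find $g\in\cG$ and $a\in\Lambda$ with $d(x,go)<c_0$ and $d(y,gao)<c_0$. By \eqref{e:lip},
\begin{equation}\label{e:pair}
d(\Phi(x),\theta_g(1))=O(1)\qquad\text{and}\qquad d(\Phi(y),\theta_g(a))=O(1).
\end{equation}
By Step~1, $\Phi$ is therefore a QI embedding with uniform constants.

For any $x\in X$ and $g\in\cG$, by \eqref{e:add}, Proposition~\ref{p:split}(i) and \eqref{e:lip},
\begin{align*}
d(\phi(x),\Phi(x))&\le d(\phi(x),\phi(go))+d(\phi(go),\Psi(g))+d(\Psi(g),\Phi(x))\\
&=O\bigl(\brho(g)+d(go,x)\bigr).
\end{align*}
By \eqref{e:inf}, if $\cR$ is a large enough constant multiple of $\cR_\epsilon$, then
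\begin{equation}\label{e:all}
d(\phi(x),\Phi(x))\le\cR(\Pi,x)\qquad\text{for all }x\in X.
\end{equation}

\textbf{Step 4.} \emph{$\Phi$ is within $O(1)$ of a product embedding.}

Splitting of globally defined embeddings is due to Nguyen \cite{Ngu}. We give the short argument available here, which keeps the constants uniform. By Proposition~\ref{p:cone}, $f_g$ induces an isomorphism between the Coxeter complexes at infinity of $F$ and $F_g$. Its effect on the types of vertices is an isomorphism $\tau_g$ from the Coxeter diagram of $X$ to that of $Y$, and $\tau_g$ can be read off from any one chamber.

For $s\in S\cap G_0$, the maps $f_g$ and $f_{gs}$ agree on a half-space. Rays of $Y$ with the same ultralimit in $Y_\omega$ are asymptotic, so the two isomorphisms agree on a chamber at infinity. Hence $\tau_g=\tau_{gs}$, and $\tau_g$ is constant on $\cG$. The components of the diagrams correspond to the factors. So we may order the factors of $Y$ in such a way that, for every $g\in\cG$, the vector $e_i'$ is tangent to $Y_j$ exactly when $e_i$ is tangent to $X_j$.

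Suppose that $x$ and $y$ in \eqref{e:pair} have the same $X_j$-coordinate. Then the exponents of $a$ belonging to $X_j$ are $O(1)$. By Step~1, the $Y_j$-coordinates of $\Phi(x)$ and $\Phi(y)$ are $O(1)$ apart. Thus $\Phi$ is within $O(1)$ of a product map, whose factors are necessarily QI embeddings. Replace $\Phi$ by this map. Since $\cR_\epsilon\ge1$, \eqref{e:all} remains true after enlarging the constant in $\cR$.
\end{proof}

The approximating map is unique in the following sense.

\begin{lemma}\label{l:unique}
Let $Z\subseteq X$ be a closed set for which almost every $g$ is admissible. If $\Phi,\Phi'\in\QIE(X,Y)$ satisfy $d(\Phi(x),\Phi'(x))=o(d(o,x))$ on $Z$, then $\Phi$ and $\Phi'$ are at bounded distance.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{p:split} with $\Pi=X$ to both maps. If $g$ is admissible for $Z$, then $d(guv,Z)=o(|v|)$ for $u\in U$. So the two maps have the same blow-downs $f_{gu}$, and by part (iii) they give the same point $\Psi(g)$. By part (i), $d(\Phi(go),\Phi'(go))$ is bounded independently of $g$. The points $go$ are coarsely dense in $X$.
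\end{proof}

\section{The size of the error}\label{s6}

Let $D$ be a sample, with data $L$ and $\mu$. For $t\ge1$ we have
\begin{equation}\label{e:growth}
\mu(B(x,t))\le e^{At}\quad(x\in X),\qquad\qquad\mu(B(x,t))\ge ce^{ct}\quad(x\in X_\mu).
\end{equation}
Indeed, by cocompactness, unit balls centered in $X_\mu$ have measure bounded above and below. The orbits of $L$ grow exponentially because $L$ is nonamenable.

Let $gL$ be a Haar-random point of $G/L$. Given this coset, let $\Pi$ be the support of a Poisson process of intensity $g_*\mu$. We call the invariant random set $\Pi$ the \emph{random translate} of $D$. By Fubini's theorem, a $G$-invariant property that holds almost surely for $\Pi$ holds almost surely for $D$.

\begin{lemma}\label{l:mix}
Each $a_i$ is mixing on the space of pairs $(gL,\Pi)$. In particular, $\Pi$ is irreducible.
\end{lemma}

\begin{proof}
Each $G_j$ is ergodic on $G/L$, since it is normal and $LG_j$ is dense. So $a_i$ is mixing on $G/L$. Consider two bounded functions that depend only on the coset and on $\Pi$ inside a ball. Such functions are dense in $L^2$. After translating one by a large power of $a_i$, they are conditionally independent given the coset. Their correlation is then that of their conditional expectations on $G/L$, which tends to zero.
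\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{tB} for samples]
Parts (i)--(iii) and \eqref{e:all} follow from Lemma~\ref{l:mix} and Section~\ref{s5}. We prove (iv).

The set $gX_\mu$, with $gL$ random, is an invariant random set. By equivariance, $\cR_{\epsilon/2}(X_\mu,\cdot)$ is therefore finite. It is also Lipschitz and $L$-invariant, so it is less than some constant $M_0$ on $X_\mu$. For $x\in X_\mu$, put
\[
h(x)=\sup_{y\in X_\mu}\bigl(d(y,D)-\eta\,d(x,y)\bigr),\qquad\eta=\epsilon^2/12.
\]
We claim that $\cR_\epsilon(D,x)\le A(1+h(x))$.

The elements $g$ with $\brho_{\epsilon/2}(X_\mu,g)+d(go,x)<M_0$ form a set of positive measure. Take one of them, together with $u'\in U$, an integer $R\ge M_0$, and $v\in F$ with $|v|\le R/\epsilon$. Definition~\ref{d:rho}, for $X_\mu$, $gu'$ and $\epsilon/2$, gives $a\in\Lambda$ with $d(ao,v)\le\epsilon R/2$. For $u\in U$ and $|w|\le R/\epsilon$, it also gives a point $y\in X_\mu$ within $\epsilon R/2$ of $gu'auw$. We have
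\[
d(x,y)\le2R/\epsilon+\epsilon R+O(1)\le3R/\epsilon
\]
once $R$ exceeds a constant. If also $R\ge4h(x)/\epsilon$, then $d(y,D)\le h(x)+\epsilon R/4\le\epsilon R/2$, and so $d(gu'auw,D)\le\epsilon R$. Hence $\brho_\epsilon(D,g)\le A(1+h(x))$, which proves the claim.

Fix a maximal $1$-separated set $\mathcal N\subseteq X_\mu$. If $h(x)>t$, then $B(y,t-2+\eta\,d(x,y))$ misses $D$ for some $y\in\mathcal N$. By \eqref{e:growth}, for large $t$ and some $c'>0$,
\[
\P(h(x)>t)\le\sum_{n\ge0}e^{A(n+1)}\exp\bigl(-ce^{c(t-2+\eta n)}\bigr)\le\exp\bigl(-e^{c't}\bigr).
\]
Together with the claim, this gives (iv).
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{tA}]
By Theorem~\ref{tB}(iv), for large $n$ the probability that $\cR(D,y)>2c^{-1}\log n$ for some $y\in\mathcal N\cap B(o,n)$ is at most $e^{An-n^2}$. The field $\cR(D,\cdot)$ is finite and Lipschitz. So the Borel--Cantelli lemma gives, almost surely,
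\begin{equation}\label{e:log}
\cR(D,x)\le M+A\log(1+d(o,x))\qquad(x\in X_\mu).
\end{equation}
The upper bound now follows from Theorem~\ref{tB}(iii).

For the lower bound, fix $x_0\in X_\mu$, and take $\gamma\in L$ with $s=d(x_0,\gamma x_0)$ large. For $l\in L$, consider the event that the Poisson process has exactly one point in each of $B(lx_0,1)$ and $B(l\gamma x_0,1)$, and no other point in $B(lx_0,10s)$. By \eqref{e:growth}, its probability is at least $\exp(-e^{A_1s})$ for a constant $A_1$.

Also by \eqref{e:growth}, the annulus $s^2\le d(x_0,\cdot)\le e^{2A_1s}$ contains at least $\exp(ce^{2A_1s})$ points $lx_0$ that are pairwise more than $20s$ apart. The corresponding events are independent. So one of them occurs with probability tending to $1$ as $s\to\infty$.

Choose values $s_k$ of $s$ that grow sufficiently fast. Almost surely, for all large $k$, there are $x_k,y_k\in D$ at distance at least $8s_k$ from the rest of $D$, with
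\[
|d(x_k,y_k)-s_k|\le2\qquad\text{and}\qquad s_k^2/2\le d(o,x_k)\le e^{3A_1s_k}.
\]
These pairs are disjoint. Let $\phi$ exchange $x_k$ with $y_k$ for each such $k$, and fix all other points. If distinct points $z,z'\in D$ do not form one of these pairs, each is moved by at most $d(z,z')/4$. So $\phi$ is $2$-bi-Lipschitz. Moreover $d(\phi(x),x)=o(d(o,x))$.

Suppose that $\Phi\in\QIE(X,X)$ satisfies $d(\phi(x),\Phi(x))=o(\log d(o,x))$ on $D$. By Lemma~\ref{l:reg}, applied to the random translate, almost every $g$ is admissible for $D$. By Lemma~\ref{l:unique}, $\Phi$ is then at bounded distance from the identity. Hence
\[
d(\phi(x_k),\Phi(x_k))\ge s_k-O(1)\ge(3A_1)^{-1}\log d(o,x_k)-O(1),
\]
a contradiction.
\end{proof}

\section{Nonexistence of QI embeddings}\label{s7}

Let $\Lambda_n=\{a_1^{k_1}\cdots a_r^{k_r}:|k_i|\le n\}$. Up to bounded error, only $e^{O(n\log n)}$ split maps on $\Lambda_n$ are relevant (Lemma~\ref{l:count}). Each of them avoids the holes of an independent sample with probability at most $e^{-cn^r}$. This comparison gives Theorem~\ref{tC}.

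For a sample of intensity $\mu$ and $s>0$, put
\[
q(s)=\exp\Bigl(-\sup_y\mu(B(y,s))\Bigr)>0.
\]
Every ball of radius $s$ misses the sample with probability at least $q(s)$.

\begin{proof}[\bf Proof of Theorem~\ref{tC}]
Passing to a random translate, we may assume that $\Pi$ is invariant. It suffices to treat fixed integers $\kappa$ and $C$. Take $\epsilon$ from Proposition~\ref{p:split}. By Lemma~\ref{l:reg} and Fact~\ref{f:erg}, almost surely $1$ is admissible and, for $t=\brho_\epsilon(1)$, the set $E=\{a\in\Lambda:\brho_\epsilon(a)\le t\}$ has positive density. Fix such a $\Pi$, and fix $y_0\in Y$.

For $K\in\N$, let $\Theta_K$ be the family of split maps $\theta$ such that $d(\theta(1),y_0)\le K$ and $\theta|_E$ is a $(K,K)$-QI embedding. This family does not depend on $D$. Suppose $\phi\in\QIE_{\kappa,C}(\Pi,D)$. By Proposition~\ref{p:split} and \eqref{e:add}, for some $K$ the map $\theta=\Psi|_\Lambda$ lies in $\Theta_K$, and $\theta(E)$ lies within $K$ of $D$. We show that for fixed $K$, almost surely no such $\theta$ exists.

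Put $I=E\cap\Lambda_n$ and $s=K+r+2$. Lemma~\ref{l:count} gives at most $e^{An\log n}$ members of $\Theta_K$ that approximate every member within $r+2$ on $I$. If $\theta$ exists, one of these representatives maps $I$ to within $s$ of $D$. For each representative and large $n$, the set $I$ contains $cn^r$ points whose images are pairwise more than $2s$ apart. The balls of radius $s$ about these images meet $D$ independently. So the existence of $\theta$ implies an event of probability at most
\[
e^{An\log n}\,(1-q(s))^{cn^r}.
\]
This tends to $0$ because $r\ge2$.
\end{proof}

For self-embeddings, the source and target are dependent, and the map might move only a thin region. We therefore work in a strip and approximate the relevant event by a local one.

\begin{proof}[\bf Proof of Theorem~\ref{tD}]
We work with the random translate $(g_*L,\Pi)$. By \eqref{e:all}, it suffices to bound the displacement of $\Phi$ by a constant, whenever $\Phi$ approximates some $\phi\in\QIE_{\kappa,C}(\Pi,\Pi)$.

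Choose $t$ so that the event $\cE=\{\cR(\Pi,o)\le t\}$ has probability at least $1/2$. Apply Proposition~\ref{p:split} to the set $X$ and the map $\Phi$. It gives a constant $K$, independent of $\phi$, such that for each $g\in G$ the map $a\mapsto\Phi(gao)$ is within $K$ of a split $(K,K)$-QI embedding $\theta$. By \eqref{e:all},
\begin{equation}\label{e:avoid}
d(\theta(a),\Pi)\le t+K\qquad\text{whenever }\cR(\Pi,gao)\le t.
\end{equation}

\emph{Claim.} There is a constant $\lambda_0$ such that, for each $g\in G$ and $b\in\{a_1,a_1^{-1},a_2\}$, almost surely every split $(K,K)$-QI embedding $\theta$ satisfying \eqref{e:avoid} has
\[
\liminf_{n\to\infty}d(\theta(b^n),gb^no)\le\lambda_0.
\]

Granting the claim, apply Lemma~\ref{l:three} to $\theta$ and the split map $a\mapsto gao$. It bounds $d(\Phi(go),go)$ by a constant. Letting $g$ run over a countable dense set proves the theorem.

\emph{Proof of Claim.} Put $s=t+K+r+2$ and $q=q(s)$. Choose a radius $R$ and an event $\cE'$, determined by $g_*L$ and $\Pi\cap B(o,R)$, with $\P(\cE\triangle\cE')\le q/16$. For $a\in\Lambda$, let $\cE_a$ and $\cE_a'$ be the translates of these events by $ga$.

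Let $b'$ be the element of $\{a_1,a_2\}$ different from $b^{\pm1}$. For a width $N$ to be chosen and $n\ge N$, consider the strip
\[
I_n=\{b^kb'^{\,l}:0\le k<n,\ 0\le l<N\}\subseteq\Lambda_n.
\]
For a split $(K,K)$-QI embedding $\theta'$, define
\[
Z_a(\theta')=\mathbf 1_{\cE_a'}\cdot\bigl(\mathbf 1_{\{\Pi\cap B(\theta'(a),s)=\emptyset\}}-q\bigr)\qquad\text{if }d(\theta'(a),gao)>R+s,
\]
and $Z_a(\theta')=0$ otherwise.

Condition on $g_*L$. The two factors of $Z_a$ depend on disjoint balls, so $Z_a$ has nonnegative mean. It takes values in $[-q,1-q]$ and depends only on $\Pi$ inside $B(gao,R)\cup B(\theta'(a),s)$. Both $a\mapsto gao$ and $\theta'$ are QI embeddings, so each of these sets meets only boundedly many of the others. We can therefore divide $I_n$ into $\Delta$ classes within which the $Z_a$ are independent, where $\Delta$ does not depend on $N$, $n$, $g$ or $\theta'$. Hoeffding's inequality, applied to each class, gives
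\[
\P\Bigl(\sum_{a\in I_n}Z_a(\theta')\le-\frac{qnN}{8}\Bigr)\le\Delta\exp\Bigl(-\frac{q^2nN}{32\Delta^2}\Bigr).
\]

By Lemma~\ref{l:count}, the split $(K,K)$-QI embeddings with $d(\theta(1),o)\le n$ are approximated within $r+2$ on $\Lambda_n$ by at most $e^{An}$ representatives. Here $A$ does not depend on $N$. Fix $N$ with $q^2N/(32\Delta^2)>A+1$. By the Borel--Cantelli lemma, almost surely for all large $n$, every representative $\theta'$ satisfies
\begin{equation}\label{e:lower}
\sum_{a\in I_n}Z_a(\theta')>-qnN/8.
\end{equation}

Now choose $\lambda_0$ large in terms of $N$, $K$, $R$ and $s$. Suppose that $\theta$ satisfies \eqref{e:avoid} and that the lower limit in the claim exceeds $\lambda_0$. For large $n$, let $\theta'$ be its representative. Then $d(\theta'(a),gao)>R+s$ for all $a\in I_n$, apart from a number of exceptions that is bounded in $n$. By \eqref{e:avoid}, the ball $B(\theta'(a),s)$ meets $\Pi$ whenever $\cE_a$ occurs. Hence
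\[
\sum_{a\in I_n}Z_a(\theta')\le\sum_{a\in I_n}\bigl(\mathbf 1_{\cE_a'\setminus\cE_a}-q\,\mathbf 1_{\cE_a'}\bigr)+O(1).
\]
The sum on the right does not involve $\theta$. By Lemma~\ref{l:mix} and Birkhoff's theorem, it is almost surely at most $(q/16-7q/16+o(1))\,nN$. This contradicts \eqref{e:lower}.
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cE}]
The orbit map $\Gamma\to X$ is a QI embedding. This is the \v Svarc--Milnor lemma in the cocompact case, and the theorem of Lubotzky, Mozes and Raghunathan \cite{LMR} in the irreducible case. If $\Gamma$ is irreducible, the sets $D_io$ are samples.

If $\Gamma$ is cocompact, take a relatively compact Borel fundamental domain $\Omega\subseteq G$. Let $\Xi$ be a Poisson process on $G$ whose intensity is the Haar measure giving $\Omega$ mass $-\log(1-p)$. Then $\{\gamma:\gamma\Omega\cap\Xi\ne\emptyset\}$ is a Bernoulli subset of parameter $p$. Its orbit image is at bounded Hausdorff distance from the sample $\Xi o$. In both cases, (i) and (ii) follow from Theorems~\ref{tC} and~\ref{tD} and \eqref{e:log}.

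For (iii), put $D=D_1o$. Let $\nu$ be the uniform measure on a finite symmetric generating set of $\Gamma$, and let $\nu_n=\frac1n\sum_{k<n}\nu^{*k}$. Define
\[
V_t=\liminf_{n\to\infty}\nu_n\{\gamma:\cR(D,\gamma o)>t\}.
\]
By Fatou's lemma and Theorem~\ref{tB}(iv), $V_t$ has mean at most $\exp(-e^{ct})$ for large $t$. By Markov's inequality and the Borel--Cantelli lemma, almost surely $V_t\le\exp(-e^{ct}/2)$ for all large integers $t$.

Given $\phi$, by \cite{KL,FW} we may take $\Phi$ to be an isometry, at the cost of an additive constant in \eqref{e:all}. Then $\Gamma'=\Phi^{-1}\Gamma\Phi$ is a nonuniform lattice in $G$. Define the continuous function $\delta(g\Gamma')=d(o,g\Gamma'o)$ on $G/\Gamma'$. Since $\phi$ takes values in the lattice, \eqref{e:all} gives a number $M'$ with
\[
\delta(\gamma^{-1}\Gamma')\le\cR(D,\gamma o)+M'\qquad(\gamma\in\Gamma).
\]

By Benoist and Quint \cite{BQ1,BQ3}, an orbit $\Gamma z\subseteq G/\Gamma'$ of the Zariski dense subgroup $\Gamma$ is either finite or dense. In the dense case, the law of $\gamma z$ under $\nu_n$ converges to the invariant probability measure $\mathrm m$. Suppose the orbit of the identity coset is infinite. Since $\nu_n$ is symmetric, it follows that $V_t\ge\mathrm m\{\delta>t+M'\}$.

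On the other hand, $\mathrm m\{\delta>t\}\ge e^{-At}$ for large $t$. To see this, note that $\delta$ is unbounded and $G$ is connected, so there is $g$ with $\delta(g\Gamma')=d(o,go)=t+2$. The map $g'\mapsto g'g\Gamma'$ sends $\{g':d(o,g'o)\le1\}$ into $\{\delta>t\}$. Its multiplicity is at most $\#\{\gamma'\in\Gamma':d(o,\gamma'o)\le2t+6\}\le e^{At}$.

This contradicts the bound on $V_t$. So the orbit is finite, and $\Gamma$ and $\Gamma'$ are commensurable. The logarithmic estimate is \eqref{e:log}.
\end{proof}

\appendix
\section{Geometric estimates}

Both lemmas concern the split maps of Definition~\ref{d:split}. The first says that the value at the identity is controlled by the behavior far out along three rays.

\begin{lemma}\label{l:three}
There is a constant $A_0$, depending only on $Y$, with the following property. If $\theta,\theta'\colon\Lambda\to Y$ are split QI embeddings, $i\ne j$ and $\sigma=\pm1$, then
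\[
d(\theta(1),\theta'(1))\le A_0\max_{b\in\{a_j,\,a_j^{-1},\,a_i^\sigma\}}\ \liminf_{n\to\infty}d\bigl(\theta(b^n),\theta'(b^n)\bigr).
\]
\end{lemma}

\begin{proof}
Let $t$ exceed the maximum, and put $p=\theta(1)$, $p'=\theta'(1)$. A QI embedding $\Z\to\R$ sends the two ends of $\Z$ to the two ends of $\R$. So the points $\theta(a_j^{\pm n})$ tend to the two ends of a line $\ell\ni p$. Likewise the points $\theta'(a_j^{\pm n})$ tend to the two ends of a line $\ell'\ni p'$. The function $d(\cdot,\ell)$ is convex on $\ell'$, and it is at most $t$ arbitrarily far out in both directions. Hence there is $z\in\ell$ with $d(p',z)\le t$.

The points $\theta(a_i^{\sigma n})$ tend to infinity along a ray $\gamma$ from $p$. The points $\theta'(a_i^{\sigma n})$ tend to infinity along a ray $\gamma'$ from $p'$. By convexity these rays are asymptotic. Let $\gamma''$ be the ray from $z$ parallel to $\gamma$ in the flat of $\theta$. It is asymptotic to $\gamma'$, and $d(p',z)\le t$, so $\gamma'$ lies within $t$ of $\gamma''$.

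Some point of $\gamma$ is within $t$ of $\gamma'$, and thus within $2t$ of $\gamma''$. The lines containing $\gamma$ and $\gamma''$ are at distance $d(p,z)\sin\alpha$, where $\alpha$ is the angle between the edge vectors $e_i'$ and $e_j'$ of $\theta$. Therefore $d(p,p')\le t+2t/\sin\alpha$. The angle $\alpha\in(0,\pi)$ takes only finitely many values.
\end{proof}

\begin{lemma}\label{l:count}
For each $K\ge1$ there is $A$ with the following property. Let $n\ge2$, $y_0\in Y$ and $1\in I\subseteq\Lambda_n$. Let $\Theta$ be a family of split maps that send $I$ into $B(y_0,Kn)$. Then there is $\Theta'\subseteq\Theta$ with $|\Theta'|\le e^{An\log n}$ such that each member of $\Theta$ is within $r+2$ on $I$ of a member of $\Theta'$. If all members of $\Theta$ are $(K,K)$-QI embeddings, one can take $|\Theta'|\le e^{An}$.
\end{lemma}

\begin{proof}
Write $\theta\in\Theta$ as $\iota(\psi_1(k_1),\dots,\psi_r(k_r))$, where $\iota(t)=\theta(1)+\sum t_ie_i'$. For a suitable $K'$, we have $|\psi_i(k)|\le K'n$ whenever $k$ is the $i$th exponent of an element of $I$.

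Record the integer parts of these at most $r(2n+1)$ numbers. There are $e^{O(n\log n)}$ possibilities. If $\theta$ is a $(K,K)$-QI embedding, the $\psi_i$ have bounded increments, and there are only $e^{O(n)}$ possibilities.

The images under $\iota$ of the $2^r$ vertices of the cube $[-K'n,K'n]^r$ lie in a ball of radius $O(n)$ about $y_0$. Fix a cover of this ball by $e^{O(n)}$ unit balls. For each vertex, record a ball containing its image. There are $e^{O(n)}$ possibilities.

Suppose two maps have the same records. The convex function $t\mapsto d(\iota(t),\iota'(t))$ is at most $2$ at the vertices, hence on the whole cube. So the two maps are within $2+r$ on $I$. Let $\Theta'$ contain one map for each record that occurs.
\end{proof}

\end{document}
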